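\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thr}{Theorem}[section]
\newtheorem{prp}[thr]{Proposition}
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thr]{Definition}
\newtheorem{exm}[thr]{Example}
\newtheorem{rmr}[thr]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\BPS}{BPS}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qv}{\mathbb Q^{\rm vir}}
\newcommand{\g}{\mathfrak g}
\newcommand{\MM}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
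\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\pD}{{}^pD}

\begin{document}
\title[Flavour symmetry of Donaldson--Thomas invariants]{On the flavour symmetry of Donaldson--Thomas invariants of quivers with potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a quiver with a homogeneous potential contain a tripled quiver with its canonical cubic potential, coupled non-degenerately to the other vertices. We prove that the corresponding Kac--Moody algebra acts integrably on the BPS cohomology, whatever the rest of the quiver and of the potential may be. Thus the Donaldson--Thomas invariants are sums of irreducible characters. We also prove that the Donaldson--Thomas invariants of a local del Pezzo surface form characters of the Lie algebra $E_n$, in every rank and without coprimality assumptions. This includes the decomposition of the sheaf-theoretic refined Gopakumar--Vafa invariants into $E_n$-representations that is expected in string theory.
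\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper we show that the Donaldson--Thomas invariants of a large class of quivers with potentials are characters of Kac--Moody algebras. We work with weighted homogeneous potentials, for which Mozgovoy \cite{Moz}, following \cite{BBS}, constructed motivic invariants and proved the Harder--Narasimhan relation. That relation is governed by the skew-symmetric form of the quiver. It gives no information on how the invariants vary along the kernel of this form.

In physics the kernel is called the flavour lattice, and it is expected that BPS states form representations of a non-abelian flavour algebra. The best known instance is a local del Pezzo surface, where the computed refined invariants assemble into representations of $E_n$, see Huang, Klemm and Poretschkin \cite{HKP}. This is much stronger than invariance under the Weyl group.

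Our first result proves this expectation when the flavour roots are carried by vertices. Let $I\subset Q_0$ span the tripled quiver of a loop-free quiver $\Gamma$, and let $\g$ be the Kac--Moody algebra of $\Gamma$. We impose one determinant condition on the arrows joining $I$ to the other vertices (Definition \ref{flavour}). The quiver need not be symmetric, the potential need not have a cut, and the moduli spaces may be singular and non-compact. Write dimension vectors as $(d,v)$ with $v\in\NN^I$. Theorem \ref{main} says that, for a generic stability parameter vanishing on $I$ and any $d\ne0$,
$$\bigoplus_{v\in\NN^I}\BPS_{d,v}\simeq\bigoplus_{\lambda}H_\lambda\otimes V_\lambda ,$$
where $V_\lambda$ are the irreducible integrable highest weight modules of $\g$ and $H_\lambda$ are graded monodromic mixed Hodge structures.

Our second result concerns a del Pezzo surface of degree $9-n$. Theorem \ref{dP} gives the same kind of decomposition, with $\g=E_n$, for the intersection cohomology of the moduli spaces of semistable sheaves with any fixed Hilbert polynomial of positive degree. Here the spaces $H_\lambda$ are intersection cohomology groups of strata in a moduli space of sheaves on a singular del Pezzo surface. As consequences we obtain the $E_n$-decomposition of the refined Gopakumar--Vafa invariants and a convexity theorem for the Chern classes of stable sheaves.

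Let us compare this with earlier work. The operators come from Nakajima's construction \cite{Nak}. Nakajima \cite{NakK3} and Yoshioka \cite{Yos} carried it over to smooth moduli spaces of sheaves, under minimality conditions that exclude strictly semistable objects. In particular, the action for one-dimensional sheaves with $\chi=1$ is essentially due to Yoshioka. Actions on the vanishing cycle cohomology of framed moduli spaces appear in \cite{VV,COZZ}. For $2$-Calabi--Yau categories the BPS Lie algebra is described in \cite{DHS}. What we add is the passage to unframed BPS invariants, with general potentials and in all classes. The main point is that the BPS sheaf of \cite{DM} is the lowest perverse cohomology of the direct image from a suitable open substack. Unlike the semistable locus of a perturbed stability parameter, this substack is preserved by the Hecke correspondences.

We do not obtain a theorem for arbitrary flavour roots, such as the non-simple ones that occur in brane tilings. For del Pezzo surfaces we use the sheaf-theoretic invariants of \cite{HST,MT} and make no claim about stable pairs.

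\section{Preliminaries}
\subsection{Quivers with potentials}
We work over $\CC$ and compose paths from right to left. For a finite quiver $Q$ we put
$$\chi(\beta,\gamma)=\sum_{i}\beta_i\gamma_i-\sum_{a:i\to j}\beta_i\gamma_j,\qquad
\langle\beta,\gamma\rangle=\chi(\beta,\gamma)-\chi(\gamma,\beta).$$
Throughout, $W$ is a \emph{homogeneous} potential: there is a function $\wt:Q_1\to\mathbb Z_{>0}$ such that all cycles of $W$ have the same weight. The weights of \cite{Moz}, which are only positive on cycles, can be made positive on arrows by adding a rational coboundary and rescaling. The critical locus of $\tr W$ on the representation space $R(Q,\gamma)$ consists of the modules over the Jacobian algebra $A_W$, and lies in the zero fibre.

Let $\theta\in\mathbb R^{Q_0}$ and $\theta\cdot\gamma=0$. A representation of dimension $\gamma$ is semistable if $\theta\cdot\underline\dim N\le0$ for all its subrepresentations $N$. We write $p:\MM_\gamma\to M_\gamma$ for the map from the stack of semistable representations of $Q$ to the moduli space. We call $\theta$ \emph{generic} if $\langle-,-\rangle$ vanishes on $\{\gamma\in\NN^{Q_0}\mid\theta\cdot\gamma=0\}$.

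\subsection{BPS sheaves}\label{bps}
We use monodromic mixed Hodge modules as in \cite{DM}, and \cite{Tub} for their extension to stacks. On a smooth stack $\mathfrak X$ we put $\Qv=\QQ\otimes\mathbb L^{-\dim\mathfrak X/2}$. The vanishing cycle functor $\varphi$ is normalized to be perverse exact, and we abbreviate $\varphi_{\tr W}$ to $\varphi_W$. For generic $\theta$ let
$$\cA_\gamma=p_*\varphi_W\Qv,\qquad \cB_\gamma=\varphi_W\IC(M_\gamma),\qquad \BPS_\gamma=H^*(M_\gamma,\cB_\gamma),$$
with $\cB_\gamma=0$ if $Q$ has no stable representation of dimension $\gamma$. The class $\Omega_\gamma=[\BPS_\gamma]$ is the Donaldson--Thomas invariant (or its dual, depending on conventions). We need three known facts.
\begin{enumerate}
\item[(B1)] The direct sum map $\oplus$ between moduli spaces is finite, and the total perverse cohomology of $\bigoplus_\gamma\cA_\gamma$ is
$$\Sym_\oplus\Big(\bigoplus_{\gamma\ne0}\cB_\gamma\otimes H^*(B\CC^*,\Qv)\Big),$$
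where $H^*(B\CC^*,\Qv)$ lies in degrees $1,3,5,\dots$ \cite[Theorem A]{DM}. So $\cA_\gamma\in\pD^{\ge1}$ and $\pH^1\cA_\gamma=\cB_\gamma$ for $\gamma\neq0$, up to a fixed half Tate twist which we suppress.
\item[(B2)] Let $\theta^+$ be a small generic perturbation of $\theta$, with moduli space $M^+_\gamma$ and BPS sheaf $\cB^+_\gamma$. Then the direct image of $\cB_\gamma^+$ under $M^+_\gamma\to M_\gamma$ is $\cB_\gamma$. This is \cite[Lemma 4.7]{Toda} for the intersection complexes of a symmetric quiver. The general case follows by passing to the local quivers, which are symmetric, and applying $\varphi_W$.
\item[(B3)] Let $\iota:\mathfrak S\to\MM_\gamma$ be the $\theta^+$-Harder--Narasimhan stratum of type $(\gamma_1,\dots,\gamma_k)$. The direct image of $\iota^!\varphi_W\Qv$ to $\prod_l\MM^+_{\gamma_l}$ is $\boxtimes_l\,\varphi_W\Qv$. This is the integral isomorphism \cite{KS}, \cite[Theorem B]{KPS}, combined with the Thom--Sebastiani theorem. There is no shift because $\langle\gamma_l,\gamma_m\rangle=0$.
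\end{enumerate}

\subsection{Quiver varieties}\label{nakajima}
Let $\Gamma$ be a quiver without loops on a vertex set $I$, and let $\overline\Gamma$ be its double. Let $\g$ be the associated symmetric Kac--Moody algebra over $\QQ$, with linearly independent simple roots $\alpha_i$ and fundamental weights $\varpi_i$. For $v,u\in\NN^I$ consider triples consisting of a representation of $\overline\Gamma$ on $\CC^v$ and graded maps $a:\CC^u\to\CC^v$, $a^*:\CC^v\to\CC^u$. Put
$$\mu=\sum_{x\in\Gamma_1}[x,x^*]+aa^*.$$
A triple is \emph{stable} if $\ker a^*$ contains no nonzero subrepresentation. On the stable locus $\GL_v$ acts freely and $\mu$ is a submersion. The map
$$\pi:N(v,u)=\mu^{-1}(0)^{\rm st}/\GL_v\longrightarrow N_0(v,u)=\mu^{-1}(0)/\!\!/\GL_v$$
is projective and semismall onto its image \cite{Nak,Kal}. Adding simple representations with zero arrows gives closed embeddings $N_0(v,u)\subset N_0(v',u)$ for $v\le v'$. Let $N_0$ be the union of these varieties and let $\cP_v=\pi_*\Qv$, a perverse sheaf on $N_0$.

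Nakajima's theorem \cite[Theorem 9.4]{Nak} says that the Hecke correspondences, with suitable signs, define morphisms
$$e_i:\cP_v\to\cP_{v-1_i},\qquad f_i:\cP_v\to\cP_{v+1_i}$$
which satisfy the relations of $\g$ when $\cP_v$ is given the weight $\sum u_i\varpi_i-\sum v_i\alpha_i$. Moreover $\cP_{v+k1_i}=0$ for $k\gg0$. These morphisms are given by algebraic cycles, so they are morphisms of Hodge modules. They are $\GL_u$-equivariant because $\GL_u$ is connected.

\section{Flavour vertices}
The \emph{tripled quiver} of $\Gamma$ is $\overline\Gamma$ with a loop $t_i$ added at every vertex. We write $t=\sum t_i$.

\begin{dfn}\label{flavour}
Let $Q_0=I\sqcup J$. We call $I$ a \emph{flavour set of type $\Gamma$} if the following holds.
\begin{enumerate}
\item The full subquiver on $I$ is the tripled quiver of $\Gamma$, and the part of $W$ supported on it is $\sum_{x\in\Gamma_1}t[x,x^*]$.
\item For $i\in I$ and $j\in J$, let $M^{ij}(z)$ be the matrix with rows indexed by the arrows $b:i\to j$, columns indexed by the arrows $a:j\to i$, and entries
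$$M^{ij}(z)_{ba}=\sum_{k\ge0}(\text{coefficient of the cycle }b\,t_i^k\,a\text{ in }W)\,z^k .$$
Then $M^{ij}$ is a square matrix, $M^{ij}(0)=0$ and $\det M^{ij}(z)\neq0$.
\end{enumerate}
We put $n_{ij}=\deg\det M^{ij}(z)$, with $n_{ij}=0$ for the empty matrix.
\end{dfn}

The condition $M^{ij}(0)=0$ holds whenever $W$ has no quadratic terms. Nothing is assumed about the other cycles of $W$. Note that the vectors $1_i$, $i\in I$, lie in the kernel of $\langle-,-\rangle$.

\begin{dfn}
We call $(Q,W,I)$ \emph{standard} if $I$ spans the tripled quiver of $\Gamma$, the arrows between $J$ and $I$ come in pairs $a:j\to i$, $a^*:i\to j$, and
$$W=t\mu+W',\qquad \mu=\sum_x[x,x^*]+\sum_a aa^*,$$
where $W'$ contains none of the loops $t_i$. In this case $n_{ij}$ denotes the number of arrows from $j$ to $i$.
\end{dfn}

\begin{prp}\label{normal}
A triple $(Q,W,I)$ with a flavour set $I$ can be replaced by a standard triple with the same vertices, skew-symmetric form, numbers $n_{ij}$ and BPS cohomology.
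\end{prp}
\begin{proof}
We use two operations. The first is a weight-preserving automorphism of the path algebra fixing the vertices. The second adds two opposite arrows $b,c$ and the term $bc$. Neither changes the stack of semistable $A_W$-modules or, by the Thom--Sebastiani theorem, the sheaf $\varphi_W\Qv$ on it. By (B1) they preserve BPS cohomology.

By homogeneity the entries of $M^{ij}$ are monomials. Choose a nonzero entry of least degree $k$, in position $(b,a)$. Substitutions of the form $a\mapsto a-\epsilon t^{m}a'$ and $b\mapsto b-\epsilon b't^m$, with $\epsilon\in\CC$, clear its row and column. Repeating this and rescaling, we make $M^{ij}$ diagonal with entries $z^k$, $k\ge1$.

Consider a diagonal term $bt^ka$ with $k\ge2$. Put $a_0=a$, add arrows $a_l:j\to i$ and $b_l:i\to j$ for $0<l<k$, and replace this term by
$$b\,t\,a_{k-1}+\sum_{l=1}^{k-1}b_l(ta_{l-1}-a_l)
=b\,t^ka+\sum_{l=1}^{k-1}(bt^{k-l}-b_l)(a_l-ta_{l-1}).$$
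The right hand side shows that this is a composition of our two operations. The new arrows have positive weights. We now have $n_{ij}$ pairs $(a,a^*)$ between $j$ and $i$, and
$$W=W_0+R,\qquad W_0=t\mu,$$
where every cycle of $R$ visits $J$ and none has the form $bt^ka$ with $k\ge1$.

It remains to remove $t$ from $R$. Say that a path has type $(\ell,k)$ if it contains $k$ loops $t_i$ and $\ell$ other arrows. Among the types with $k\ge1$ occurring in $R$, choose one with $\ell$ minimal and then $k$ maximal. We have $\ell\ge3$. Let $R_{\ell,k}$ be the corresponding part of $R$.

Each cycle of $R_{\ell,k}$ contains a subpath $t\,y_s\cdots y_1a$, where $s\ge0$, $y_m\in\overline\Gamma_1$ and $a$ starts in $J$. We have
$$t\,y_s\cdots y_1a=\sum_m y_s\cdots(ty_m-y_mt)\cdots y_1a+y_s\cdots y_1ta .$$
Here $ty-yt=\pm\partial_{y^*}W_0$ and $ta=\partial_{a^*}W_0$. So, up to rotation of cycles,
$$R_{\ell,k}=\sum_y p_y\,\partial_yW_0,$$
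where $y$ runs over $\overline\Gamma_1$ and the arrows $a^*$. Each $p_y$ is a combination of paths parallel to $y$, of weight $\wt y$ and type $(\ell-1,k-1)$, which visit $J$.

The substitution $y\mapsto y-p_y$ is unipotent on each finite-dimensional weight space, hence an automorphism. Its first order effect on $W_0$ cancels $R_{\ell,k}$. Its first order effect on cycles of $R$ of type $(2,0)$ has type $(\ell,k-1)$. All other new cycles have more than $\ell$ arrows different from the $t_i$. Every new cycle visits $J$. Only finitely many types occur in weight $\wt W$, so the process terminates.
\end{proof}

\section{The action on BPS cohomology}
Until Theorem \ref{main}, the triple $(Q,W,I)$ is standard. Let $\theta$ be generic with $\theta|_I=0$. Fix $d\in\NN^J\setminus\{0\}$ with $\theta\cdot d=0$, and put
$$u_i=\sum_{j\in J}n_{ij}d_j,\qquad \lambda(d,v)=\sum_{i\in I} u_i\varpi_i-\sum_{i\in I} v_i\alpha_i .$$
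For $\gamma=(d,v)$ let $\MM^\circ_\gamma\subset\MM_\gamma$ be the open substack of representations having no nonzero subrepresentation supported on $I$. For an open substack $\mathfrak U\subset\MM_\gamma$ let $\cA(\mathfrak U)$ be the direct image of $\varphi_W\Qv|_{\mathfrak U}$ to $M_\gamma$.

\begin{lmm}\label{lowest}
We have $\cA(\MM^\circ_\gamma)\in\pD^{\ge1}$ and $\pH^1\cA(\MM^\circ_\gamma)\simeq\cB_\gamma$.
\end{lmm}
\begin{proof}
Consider slope stability for $\theta^+=\theta+\varepsilon\sum_{i\in I}1_i$, where $\varepsilon>0$ is small and transcendental over the field generated by the coordinates of $\theta$. Vectors of equal $\theta^+$-slope then have equal $\theta$-slope, so $\theta^+$ is generic for all slopes occurring below.

The $\theta^+$-Harder--Narasimhan factors of a point of $\MM_\gamma$ are $\theta$-semistable. Those supported on $I$ are exactly the ones with the largest possible slope $\varepsilon$. Hence
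$$\MM^+_\gamma\subset\MM^\circ_\gamma\subset\MM_\gamma$$
are open unions of Harder--Narasimhan strata.

By (B1) for $\theta^+$ and by (B2), we have $\cA(\MM^+_\beta)\in\pD^{\ge1}$ and $\pH^1\cA(\MM^+_\beta)\simeq\cB_\beta$ for all $0<\beta\le\gamma$ with $\theta\cdot\beta=0$. By (B3) and the finiteness of $\oplus$, the local cohomology along a stratum with $k$ factors has direct image in $\pD^{\ge k}$. All strata outside $\MM_\gamma^+$ have $k\ge2$. The long exact sequences therefore give $\cA(\MM^\circ_\gamma)\in\pD^{\ge1}$ and injections
$$\cB_\gamma=\pH^1\cA(\MM_\gamma)\hookrightarrow\pH^1\cA(\MM^\circ_\gamma)\hookrightarrow\pH^1\cA(\MM^+_\gamma)\simeq\cB_\gamma .$$
They are isomorphisms because $\cB_\gamma$ has finite length.
\end{proof}

Let $Q'$ be the quiver $Q$ with the loops $t_i$ removed.

\begin{lmm}\label{forget}
An $A_W$-module is semistable if and only if it is semistable as a representation of $Q'$. Its largest submodule supported on $I$ coincides with its largest $Q'$-subrepresentation supported on $I$.
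\end{lmm}
\begin{proof}
In $A_W$ we have
$$ta=-\partial_{a^*}W',\qquad a^*t=-\partial_aW',\qquad ty-yt=\pm\partial_{y^*}W'\quad(y\in\overline\Gamma_1).$$
Hence, for a path $q$ in $Q'$ from $J$ to $I$, the element $tq$ is a combination of such paths. Likewise, for a path $q$ in $Q'$ from $I$ to $J$, the element $qt$ is a combination of such paths.

Let $N$ be a $Q'$-subrepresentation. By the first observation, the $Q'$-subrepresentation generated by $\bigoplus_{j\in J}N_j$ is $t$-invariant. As $\theta|_I=0$, it has the same value of $\theta$ as $N$. This proves the first claim. The largest $Q'$-subrepresentation supported on $I$ is the common kernel of all $Q'$-paths from $I$ to $J$. It is $t$-invariant by the second observation.
\end{proof}

Let $R_J$ be the space of $d$-dimensional representations of the full subquiver on $J$. A representation of $Q'$ of dimension $(d,v)$ is a point of $R_J$ together with a triple as in Section \ref{nakajima}, where $\CC^{u_i}=\bigoplus_{a:j\to i}\CC^{d_j}$. Since $\theta|_I=0$, King's semi-invariants for $\theta$ are $\GL_v$-invariant. Adding simple summands supported on $I$ changes neither semistability nor $\tr W'$. So the semistable locus and the function $\tr W'$ are pulled back from $N_0\times R_J$, independently of $v$. We obtain maps
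$$\mathfrak N_v=[(N(v,u)\times R_J)^{\rm ss}/\GL_d]\xrightarrow{\ \pi\ }[(N_0\times R_J)^{\rm ss}/\GL_d]\xrightarrow{\ \kappa\ }Z,$$
where $Z$ is the good quotient. For any finite set of vectors $v$ one may replace $N_0$ by a single variety $N_0(v',u)$.

\begin{lmm}\label{reduce}
Forgetting $t$ identifies the critical locus $\mathfrak C$ of $\tr W$ in $\MM^\circ_\gamma$ with the critical locus of $\tr W'$ in $\mathfrak N_v$. Under this identification $\varphi_W\Qv\simeq\varphi_{W'}\Qv$.
\end{lmm}
\begin{proof}
Let $U\subset R(Q',\gamma)$ be the open set of semistable representations with no nonzero subrepresentation supported on $I$, and let $\mathfrak t=\Lie\GL_v$. By Lemma \ref{forget}, $[(U\times\mathfrak t)/\GL_\gamma]$ is an open neighbourhood of $\mathfrak C$ in $\MM^\circ_\gamma$. On it
$$\tr W=\tr(t\mu)+\tr W'.$$
The map $\mu:U\to\mathfrak t$ is a submersion, and $U_0=\mu^{-1}(0)$ satisfies $[U_0/\GL_\gamma]=\mathfrak N_v$. The first claim is now the rule of Lagrange multipliers.

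Let $r:U\times\mathfrak t\to U$ be the projection. Applying $r_!\varphi_W$ to $\QQ_{U\times\mathfrak t}\to\QQ_{U_0\times\mathfrak t}$ gives an equivariant morphism
$$r_!\varphi_W\QQ_{U\times\mathfrak t}\longrightarrow\varphi_{W'}\QQ_{U_0}\otimes\mathbb L^{\dim\mathfrak t}.$$
We check locally on $U$ that it is an isomorphism. Choose analytic coordinates $(\mu,y)$ and write $\tr W'=g(y)+\tr(h(\mu,y)\mu)$. The translation $t\mapsto t-h$ commutes with $r$ and turns $\tr W$ into $\tr(t\mu)+g(y)$. The Thom--Sebastiani theorem reduces the claim to the quadratic form $\tr(t\mu)$, where it is the usual dimensional reduction isomorphism. Finally, $\dim\MM_\gamma-\dim\mathfrak N_v=2\dim\mathfrak t$, so the normalizations agree.
\end{proof}

\begin{thr}\label{main}
Let $W$ be homogeneous, and assume that $I$ is a flavour set of type $\Gamma$ or that $(Q,W,I)$ is standard. Let $\theta$ be generic with $\theta|_I=0$, and let $d\in\NN^J\setminus\{0\}$ satisfy $\theta\cdot d=0$. Then $\bigoplus_v\BPS_{d,v}$ is an integrable $\g$-module in which $\BPS_{d,v}$ has weight $\lambda(d,v)$. The action preserves the cohomological degree and the monodromic mixed Hodge structure. Consequently
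$$\bigoplus_{v\in\NN^I}\BPS_{d,v}\simeq\bigoplus_{\lambda\ {\rm dominant}}H_\lambda\otimes V_\lambda$$
for some finite-dimensional graded monodromic mixed Hodge structures $H_\lambda$.
\end{thr}
\begin{proof}
By Proposition \ref{normal} we may assume that the triple is standard. Let $C\subset M_\gamma$ be the closure of $p(\mathfrak C)$, with the reduced structure. It supports $\cA(\MM^\circ_\gamma)$, and its points are $A_W$-modules. By Lemma \ref{forget}, forgetting $t$ defines a morphism $\rho:C\to Z$.

We claim that $\rho$ is finite. Let $Z_s\subset Z$ be the affine open set defined by a semi-invariant $s$. Its preimage is defined by the same semi-invariant, so it is affine. The functions on this preimage embed into the functions on the part of $\mathfrak C_{\rm red}$ lying over $Z_s$. These form a finite $\mathcal O(Z_s)$-module, because $\mathfrak C$ is closed in $\mathfrak N_v$, the map $\pi$ is projective and $\GL_d$ is reductive. This proves the claim.

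Thus $\rho_*$ is perverse exact. Using Lemmas \ref{lowest} and \ref{reduce}, and the fact that $\varphi$ commutes with the proper direct image $\pi_*$, we get
$$\rho_*\cB_{d,v}\simeq\pH^1\big(\rho_*\cA(\MM^\circ_\gamma)\big)\simeq\pH^1\big(\kappa_*\varphi_{W'}(\cP_v\boxtimes\Qv_{R_J})\big),$$
where restriction to the semistable locus is understood. Hence $\BPS_{d,v}\simeq\Phi(\cP_v)$ for the $\QQ$-linear functor
$$\Phi(\cP)=H^*\Big(Z,\ \pH^1\big(\kappa_*\varphi_{W'}(\cP\boxtimes\Qv_{R_J})\big)\Big)$$
on $\GL_u$-equivariant Hodge modules on $N_0$. This functor does not depend on $v$. Applying it to the morphisms $e_i,f_i$ of Section \ref{nakajima} gives the action.

The resulting module is integrable, its weight spaces are finite-dimensional, and its weights are bounded above. So it is a direct sum of modules $V_\lambda$ \cite[Theorem 10.7]{Kac}. The space $H_\lambda$ is the common kernel of the $e_i$ in weight $\lambda$.
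\end{proof}

\begin{crl}
Under the assumptions of Theorem \ref{main} we have
$$\sum_v\Omega_{d,v}\,e^{\lambda(d,v)}=\sum_\lambda[H_\lambda]\ch V_\lambda .$$
Let $m=\lambda(d,v)(\alpha_i^\vee)$. If $m\ge0$, then $\BPS_{d,v}\simeq\BPS_{d,v+m1_i}$, and $\BPS_{d,v}$ is a direct summand of $\BPS_{d,v+k1_i}$ for $0\le k\le m$.
\end{crl}
\begin{proof}
Take classes for the first statement. For the second, restrict to the $\mathfrak{sl}_2$ generated by $e_i$ and $f_i$.
\end{proof}

\begin{rmr}
Each $H_\lambda$ is a direct summand of a BPS cohomology group. So if these groups are pure, or of Tate type, then so are the $H_\lambda$. The proof also shows that every morphism $\cP_v\to\cP_{v'}$ acts on BPS cohomology, and not only those coming from $\g$.
\end{rmr}

\begin{exm}
The determinant condition cannot be dropped. Let $I=\{i\}$ and $J=\{j\}$, with one loop $t$ at $i$ and one pair of arrows $a,a^*$. Take $\theta=0$ and $d=1$. For $W=taa^*$ the space $\BPS_{1,v}$ is one-dimensional for $v=0,1$ and zero otherwise. This is the standard representation of $\mathfrak{sl}_2$. For $W=0$ there are simple representations of every dimension $(1,v)$, and $M_{(1,v)}\simeq\mathbb A^{2v}$. So $\BPS_{1,v}$ is a line in degree $-2v$ for all $v\ge0$, and there is no action with the stated properties.
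\end{exm}

\section{Local del Pezzo surfaces}
In this section the flavour roots are carried by $(-2)$-curves on a degeneration of the surface. We keep the use of the lowest perverse cohomology, but compute it by a dimension estimate.

\subsection{Statement}
Let $Y$ be a del Pezzo surface obtained by blowing up $n$ points of $\mathbb P^2$, where $3\le n\le8$. The lattice $K_Y^\perp$ has a basis of $(-2)$-classes $C_1,\dots,C_n$ whose Dynkin diagram is $E_n$. Here $E_3=A_2\times A_1$, $E_4=A_4$ and $E_5=D_5$. Let $\g$ be the corresponding Lie algebra.

Fix a Hilbert polynomial $P$ of positive degree with respect to $-K_Y$. It determines the rank, the degree $-c_1\cdot K_Y$ and the Euler characteristic. We identify a class $c\in\operatorname{Pic}Y$ of this degree with the weight $\sum_i(c\cdot C_i)\varpi_i$. Adding $C_i$ to $c$ subtracts $\alpha_i$ from the weight.

Let $M(P,c)$ be the closure of the stable locus in the moduli space of Gieseker semistable sheaves with invariants $(P,c)$, and put
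$$\BPS(P,c)=H^*\big(M(P,c),\IC\big).$$
These are the Donaldson--Thomas invariants of the total space of $K_Y$, see \cite{Mei,MM}. In rank zero there is a support map $h:M(P,c)\to|c|$. By the relative and absolute hard Lefschetz theorems,
$$\sum_{k,l}\dim H^l\big(|c|,\pH^kh_*\IC\big)\,x^ky^l$$
is the character of a representation of $\mathfrak{sl}_2\times\mathfrak{sl}_2$. The multiplicities $N^c_{j_L,j_R}$ of its irreducible summands are the refined Gopakumar--Vafa invariants \cite{HST,MT}.

\begin{thr}\label{dP}
There are projective varieties $\overline M_\lambda$, indexed by dominant weights of $\g$ and almost all empty, such that, as graded vector spaces,
$$\BPS(P,c)\simeq\bigoplus_\lambda H^*(\overline M_\lambda,\IC)\otimes V_\lambda[c]$$
for all $c$, where $V_\lambda[c]$ is the weight space. In rank zero there are integers $m^\lambda_{j_L,j_R}\ge0$ such that
$$\sum_cN^c_{j_L,j_R}\,e^c=\sum_\lambda m^\lambda_{j_L,j_R}\ch V_\lambda .$$
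\end{thr}

\subsection{Sheaves on weak del Pezzo surfaces}
Let $X$ be a weak del Pezzo surface, and let $f:X\to\bar X$ contract its $(-2)$-curves $C_i$. Then $-K_{\bar X}$ is ample, $K_X=f^*K_{\bar X}$ and $Rf_*\mathcal O_X=\mathcal O_{\bar X}$ \cite{Dem}.

Let $\cF$ be the category of coherent sheaves $F$ with $Rf_*F=0$. It is the extension closure of the sheaves $S_i=\mathcal O_{C_i}(-1)$. By the McKay correspondence it is equivalent to the category of finite-dimensional modules over the preprojective algebra of the Dynkin diagram of the $C_i$, with simple objects $S_i$ \cite{KV,VdB}. We write $\Pi_i$ for the projective cover of $S_i$ in $\cF$.

Let $G$ be a sheaf on $\bar X$ without zero-dimensional subsheaves. A \emph{lift} of $G$ is a sheaf $E$ with $Rf_*E=G$. We call it \emph{generated} if $f^*G\to E$ is surjective. We will often use that $R^1f_*$ is right exact.

\begin{lmm}\label{lifts}
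\begin{enumerate}
\item The sheaf $f^*G$ is a lift of $G$. For any lift $E$, the kernel and cokernel of $f^*G\to E$ lie in $\cF$.
\item There is a largest subsheaf $\Pi\subset f^*G$ lying in $\cF$. The lift $T(G)=f^*G/\Pi$ satisfies $\Hom(\cF,T(G))=0$. Moreover $\Pi\simeq\bigoplus\Pi_i^{\lambda_i}$, where $\lambda_i=c_1(T(G))\cdot C_i$.
\item Let $G,G'$ be semistable with the same reduced Hilbert polynomial, where $G'=0$ is allowed, and let $E,E'$ be lifts. If $E'$ is generated or $E=T(G)$, then $\Ext^2(E,E')=0$.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) Since $Rf_*Lf^*G=G$, we have $R^1f_*f^*G=0$ and an exact sequence
$$0\to R^1f_*L_1f^*G\to G\to f_*f^*G\to0 .$$
Its first term is zero-dimensional, hence zero. The image of $f^*G\to E$ is again a lift of $G$, and the second claim follows.

(2) Let $F\in\cF$, and let $F'$ be the image of a map from $F$ to a lift of $G$. Then $R^1f_*F'=0$, and $f_*F'\subset G$ is zero-dimensional. So $F'\in\cF$. This gives the existence of $\Pi$ and $\Hom(F,T)=0$, where $T=T(G)$. By Serre duality $\Ext^2(T,F)=0$.

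By adjunction $\Hom(f^*G,F)=\Ext^1(f^*G,F)=0$. Therefore $\Hom(T,F)=0$, and $\Hom(\Pi,F)\simeq\Ext^1(T,F)$ is exact in $F$. So $\Pi$ is projective, and $\dim\Hom(\Pi,S_i)=-\chi(T,S_i)=\lambda_i$.

(3) The dual space is $\Hom(E',E\otimes K_X)$. We have $\Hom(G',G\otimes K_{\bar X})=0$ by semistability. So any map $E'\to E\otimes K_X$ factors through the cokernel of $f^*G'\to E'$. This cokernel lies in $\cF$, and the map vanishes in both cases.
\end{proof}

There is a weak del Pezzo surface $X_0$ of degree $9-n$ whose $(-2)$-curves form the full diagram $E_n$. To obtain it, blow up $n$ infinitely near points along a smooth plane cubic, starting at a flex. The space of iterated blow-ups of $\mathbb P^2$ is irreducible. So we can choose a family $\mathcal X\to\Delta$ of marked weak del Pezzo surfaces over a smooth connected curve, with fibres $X_0$ and $X_1=Y$. The anticanonical models form a flat family $\bar{\mathcal X}\to\Delta$, and $f$ extends to $f:\mathcal X\to\bar{\mathcal X}$.

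Let $\bar\MM\to\bar M$ be the relative stack and moduli space of semistable sheaves on $\bar{\mathcal X}/\Delta$ with Hilbert polynomial $P$. The scheme $\bar M$ is projective over $\Delta$. Let $\MM^\circ_c$ be the stack of generated lifts of such sheaves with first Chern class $c$. It is open in the stack of sheaves on $\mathcal X/\Delta$.

\begin{lmm}\label{proper}
The stack $\MM^\circ_c$ is smooth over $\Delta$, and $f_*:\MM^\circ_c\to\bar\MM$ is projective.
\end{lmm}
\begin{proof}
Smoothness follows from Lemma \ref{lifts}(3). Since $R^1f_*$ vanishes on lifts, $f_*$ preserves flat families and commutes with base change. We claim that $\MM^\circ_c$ is the relative Quot scheme over $\bar\MM$ of quotients of $f^*G$ with invariants $(P,c)$. Indeed, the kernel $N$ of such a quotient satisfies $\chi(N\otimes K^{m})=0$ for all $m$. As $R^1f_*N$ is zero-dimensional, so is $f_*N\subset G$. Hence $f_*N=0$, and then $R^1f_*N=0$. Thus the quotient is a lift of $G$.
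\end{proof}

Let $p:\MM^\circ_c\to\bar M$ be the composite map, and let $\cK_{c,s}=p_*\Qv$ be the direct image for the fibre over $s\in\Delta$. By Kinjo \cite{Kin}, the direct image along the good moduli morphism $\bar\MM\to\bar M$ preserves purity and commutes with base change and with vanishing cycles. By Lemma \ref{proper} the same holds for $p$.

\subsection{The lowest perverse cohomology}
Fix $s\in\{0,1\}$ and work in the fibre over $s$. The Euler form is symmetric on all lifts considered below, because their ranks and degrees are proportional. For a class $\lambda$, let $M_\lambda\subset\bar M$ be the set of stable sheaves $G$ with $c_1(T(G))=\lambda$. It lies in the image of $\MM^\circ_\lambda$, and lifts of $G$ in this stack have only scalar endomorphisms. Hence
\begin{equation}\label{dimM}
\dim M_\lambda\le1-\chi(T(G),T(G)).
\end{equation}
As $K^\perp$ is negative definite, only finitely many $M_\lambda$ are nonempty. The next estimate follows the method of Crawley-Boevey \cite{CB}.

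\begin{lmm}\label{estimate}
We have $\cK_{c,s}\in\pD^{\ge1}$, and the support of every simple summand of $\pH^1\cK_{c,s}$ meets the stable locus.
\end{lmm}
\begin{proof}
Let $y=G_1\oplus\dots\oplus G_k\in\bar M$, with all $G_j$ stable, and put $T_j=T(G_j)$. We filter any $E\in p^{-1}(y)$ as follows.

If $m=\dim\Hom(E,S_i)>0$ for some $i$, then the evaluation map $E\to S_i^m$ has image in $\cF$, and so is surjective. Its kernel $E'$ is a lift of $f_*E$. Since $\Ext^1(S_i,S_i)=0$, we have $\Hom(E',S_i)=0$, that is, $\Ext^2(S_i^m,E')=0$.

If there is no such $i$, then $E$ is generated, by Lemma \ref{lifts}(1). A surjection $f_*E\to G_j$ then induces a surjection $E\to T_j$. Its kernel $E'$ is a lift of a semistable sheaf or of zero, and $\Ext^2(T_j,E')=0$ by Lemma \ref{lifts}(3).

We continue with $E'$ until we reach zero. Let $F_1,F_2,\dots$ be the successive quotients. Only finitely many such sequences occur, as the classes $C_i$ are linearly independent. At each step the stack of extensions of $F_l$ by $E'$ has dimension $-\chi(F_l,E')$. So the part of $p^{-1}(y)$ with a given sequence has dimension at most
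$$-\sum_{l<l'}\chi(F_l,F_{l'})-\sum_l\dim\End F_l .$$
Now $\dim\MM^\circ_c=-\chi(E,E)$ and $\chi(S_i^m,S_i^m)=2\dim\End(S_i^m)$. It follows that
$$2\dim p^{-1}(y)\le\dim\MM^\circ_c+\sum_{j=1}^k\big(\chi(T_j,T_j)-2\big).$$
Suppose that $y$ is a general point of an irreducible subvariety $D\subset\bar M$. By \eqref{dimM}, applied to the $G_j$, we have $\dim D\le\sum_j(1-\chi(T_j,T_j))$. Therefore
$$2\dim p^{-1}(y)+\dim D\le\dim\MM^\circ_c-k .$$

The complex $\cK_{c,s}$ is pure, so it is a sum of shifted simple perverse sheaves. A summand with support $D$ in perverse degree $q$ gives a nonzero class in the costalk at $y$ in degree $q+\dim D$. This is a Borel--Moore homology class of $p^{-1}(y)$ of degree $\dim\MM^\circ_c-q-\dim D$. That degree is at most $2\dim p^{-1}(y)$, so $q\ge k$. Both claims follow.
\end{proof}

For $s=1$ the map $p$ is a $\CC^*$-gerbe over the stable locus of $M(P,c)$. The lemma gives
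\begin{equation}\label{generic}
\pH^1\cK_{c,1}\simeq\IC(M(P,c)).
\end{equation}
For $s=0$ let $\overline M_\lambda$ be the closure of $M_\lambda$.

\begin{prp}\label{special}
We have $\pH^1\cK_{c,0}\simeq\bigoplus_\lambda\IC(\overline M_\lambda)\otimes V_\lambda[c]$.
\end{prp}
\begin{proof}
By Lemma \ref{estimate} we may restrict to the stable locus $\bar M^{\rm st}$. Over it, $\MM^\circ_c$ is a $\CC^*$-gerbe over a smooth space $M^\circ_c$ of dimension $1-\chi(E,E)$, and $\pi_c:M^\circ_c\to\bar M^{\rm st}$ is proper. It suffices to show that $\pi_{c*}\Qv$ is the stated perverse sheaf.

Let $G\in M_\lambda$. By Lemma \ref{lifts}, $\lambda$ is dominant, and the generated lifts of $G$ correspond to the quotients of $\Pi=\bigoplus\Pi_i^{\lambda_i}$. Thus $\pi_c^{-1}(G)$ is empty unless $c=\lambda+\sum v_iC_i$ with $v_i\ge0$. In that case it is the Grassmannian of quotients of $\Pi$ of dimension $v$. This Grassmannian is homeomorphic to a Lagrangian quiver variety \cite{Lus,ST}. By \cite{Nak} it has $\dim V_\lambda[c]$ irreducible components, all of dimension
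$$\sum_iv_i\lambda_i+\tfrac12\Big(\sum_i v_iC_i\Big)^2=\tfrac12\big(\dim M_c^\circ-\dim M^\circ_\lambda\big).$$

In particular, $M_\lambda$ is the image of $\pi_\lambda$ minus the images of the $\pi_{\lambda'}$ with $\lambda'>\lambda$ in the dominance order. So it is locally closed, and $\pi_\lambda$ is bijective over it. Hence $M_\lambda$ is homeomorphic to an open subset of $M^\circ_\lambda$. We conclude that $\pi_c$ is semismall, and that its relevant strata are the components of the $M_\lambda$.

It remains to see that the monodromy does not permute the components of a fibre. Fix a periodic sequence $i_1,i_2,\dots$ containing all vertices. For a module in $\cF$, remove its largest quotient that is a sum of copies of $S_{i_1}$, then do the same with $S_{i_2}$, and so on, recording the multiplicities. Applied to the kernel of $E\to T(G)$, this is a constructible function on $\pi_c^{-1}(M_\lambda)$. Its generic values distinguish the components of a fibre, by the string parametrization of the components of Lusztig's nilpotent variety \cite{KaS,Lus}. So the local system of top homology groups is constant, and the decomposition theorem for semismall maps finishes the proof.
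\end{proof}

\begin{proof}[Proof of Theorem \ref{dP}]
Since $\MM^\circ_c$ is smooth over $\Delta$, the complex $p_*\QQ$ has no vanishing cycles at any point of $\Delta$. The same is then true for its perverse cohomology sheaves, and their restrictions to the fibres are perverse up to the usual shift. Hence the sheaves $\pH^1\cK_{c,s}$ are the restrictions of one complex on $\bar M$ with no vanishing cycles. As $\bar M\to\Delta$ is proper, their cohomology does not depend on $s$. The first claim follows from \eqref{generic} and Proposition \ref{special}.

In rank zero, let $\bar h$ be the support map from $\bar M_{\rm red}$ to the relative Chow variety of $\bar{\mathcal X}/\Delta$. For $s=1$ it restricts on $M(P,c)$ to $h$ followed by a finite map. The same argument shows that the dimensions of $H^l(\pH^k\bar h_*\pH^1\cK_{c,s})$ do not depend on $s$. By the hard Lefschetz theorems, each space
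$$\bigoplus_{k,l}H^l\big(\pH^k\bar h_*\IC(\overline M_\lambda)\big)$$
is a representation of $\mathfrak{sl}_2\times\mathfrak{sl}_2$. We let $m^\lambda_{j_L,j_R}$ be its multiplicities.
\end{proof}

\begin{crl}
Let $c,c'\in\operatorname{Pic}Y$ have the degree prescribed by $P$, and assume that $c'$ lies in the convex hull of the Weyl group orbit of $c$. Then
$$\dim\BPS^k(P,c')\ge\dim\BPS^k(P,c)\qquad\text{for all }k.$$
In particular, if $Y$ has a stable sheaf with invariants $(P,c)$, then it has one with invariants $(P,c')$.
\end{crl}
\begin{proof}
The difference $c-c'$ lies in the root lattice. So $\dim V_\lambda[c']\ge\dim V_\lambda[c]$ for every $\lambda$.
\end{proof}

\begin{exm}
Let $n=8$ and $P(m)=m+1$. Each of the $240$ lines contributes a point. For $c=-K_Y$ the moduli space is the blow-up of $Y$ at the base point of the anticanonical pencil, with even Betti numbers $1,10,1$. Together they give the adjoint representation of $E_8$, of dimension $240+8$, with spin $(0,0)$, and the trivial representation with spin $(\frac12,\frac12)$. This agrees with \cite{HKP}.
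\end{exm}

\end{document}
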